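# Optimal rates in the strong invariance principle under projective conditions, with an application to ergodic toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the almost sure invariance principle with the Komlós–Major–Tusnády rate $o(n^{1/p})$, for every $p>2$, for stationary and possibly non-adapted sequences in $L^p$. The dependence conditions involve only conditional first and second moments of the partial sums. We deduce this rate for every ergodic automorphism of the torus, hyperbolic or not, and every observable whose $L^p$ modulus of continuity is $O(|\log t|^{-a})$ with $a>1-1/p$. Both the exponent $1/p$ and the threshold $1-1/p$ are sharp.

## 1. Introduction and results

For a stationary sequence $(X_k)$ put $S_n=X_1+\dots+X_n$. We seek i.i.d. $N(0,\sigma^2)$ variables $Z_i$, on an enlarged probability space, for which
$$\Delta_n=\max_{k\le n}\Big|S_k-\sum_{i\le k}Z_i\Big|$$
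is small. We say that **ASIP($p$)** holds if one can achieve $\Delta_n=o(n^{1/p})$ almost surely. For centered i.i.d. variables in $L^p$, $p>2$, this is the optimal theorem of Komlós, Major and Tusnády [KMT] and Major [Ma].

Let $T$ be an ergodic automorphism of $\mathbb T^d$, with Haar measure $\mathbf m$. It is given by an integer matrix $A$ of determinant $\pm1$ with no root of unity among its eigenvalues. Eigenvalues of modulus one are allowed. Let $f$ be real and centered, with Fourier coefficients $c_w$, and let $X_k=f\circ T^k$.

### Previous results

Dedecker, Merlevède and Pène considered, for $2<p\le4$, the condition
$$\sum_{|w|\ge b}|c_w|^{p/(p-1)}=O\big((\log b)^{-\theta}\big).\tag{1}$$

- In [DMP1, Theorem 2.1] they obtain $\Delta_n=o(n^{1/p}(\log n)^{1/2+1/p+\varepsilon})$. They assume (1) with $\theta>\frac{p^2-2}{p(p-1)}$, and $\sum_{|w|\ge b}|c_w|^2=O((\log b)^{-\beta})$ with $\beta>3-4/p$.
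- In [DMP2] they obtain $\Delta_n=o(n^{1/p}\log n)$. They assume (1) with $\theta>1$, and $\sum_{|w|\ge b}|c_w|^2=O(b^{-\zeta})$ for some $\zeta>0$.

To my knowledge, no rate below $n^{1/4}$ was known for non-hyperbolic $T$, even for smooth $f$. The same barrier appears in the general theorems under projective conditions [DDM, DMP1], spectral conditions [Go] and mixing-type conditions [DMR].

Better rates are known when there is an underlying independence structure. This covers functions of i.i.d. sequences [BLW], regenerative Markov chains [MR2], and Hölder observables of systems with Young towers [Ko, CDKM]. The last class includes hyperbolic automorphisms.

### New results

Let $\omega_p(f,t)=\sup_{|h|\le t}\|f(\cdot+h)-f\|_p$.

**Theorem 1.** *Let $T$ be any ergodic automorphism of $\mathbb T^d$ and let $2<p<\infty$. Let $f\in L^p$ be centered, with*
$$\omega_p(f,t)=O(|\log t|^{-a})\quad(t\to0)\tag{2}$$
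*for some $a>1-1/p$. Then $\sigma^2=\sum_{k\in\mathbb Z}\int f\cdot f\circ T^k\,d\mathbf m$ converges absolutely, and ASIP($p$) holds with this variance. The hypothesis is satisfied whenever (1) holds with some $\theta>1$.*

Since $\frac{p^2-2}{p(p-1)}>1$, this contains both results quoted above. It removes the restriction $p\le4$, the logarithmic factor, and the second Fourier condition. For Hölder $f$ it gives $o(n^\varepsilon)$ for every $\varepsilon>0$, which is new in the non-hyperbolic case.

**Theorem 2.** *For every ergodic $T$, every $p>2$ and every $a>0$, there is a centered $f\in L^p$ satisfying (2) such that, for every coupling with an i.i.d. centered Gaussian sequence,*
$$\mathbb P\Big(\limsup_{n\to\infty}\frac{\Delta_n}{n^{1/p}(\log n)^{1-1/p-a}}>0\Big)\ge\frac14 .$$

Thus Theorem 1 fails at $a=1-1/p$, and no value of $a$ gives an exponent smaller than $1/p$.

Theorem 1 follows from a general criterion. Let $\vartheta$ be an invertible, bimeasurable, probability-preserving map. Let $\mathcal F_k=\vartheta^{-k}\mathcal F_0$ be an increasing filtration, and put $E_k=E(\cdot\mid\mathcal F_k)$ and $X_k=X_0\circ\vartheta^k$. The sequence need not be adapted.

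**Theorem 3.** *Let $2<p<\infty$ and $X_0\in L^p$. Suppose that, for some $0\le\tau<1/p$,*
$$\|E_0S_n\|_p+\|S_n-E_nS_n\|_p+\big\|(E_0S_n^2)^{1/2}-\|S_n\|_2\big\|_p=O(n^\tau).\tag{3}$$
*Then $\sigma^2=\lim_j2^{-j}ES_{2^j}^2$ exists, and ASIP($p$) holds with $(Z_i)$ independent of $\mathcal F_0$.*

**Corollary 4.** *Let $p>2$, and let $(X_k)$ be stationary, centered and in $L^p$. Then ASIP($p$) holds in each of the following cases.*

1. *The $X_k$ are martingale differences and $\|E_0S_n^2-ES_n^2\|_{p/2}=O(n^b)$ for some $b<2/p$.*
2. *The $X_k$ are bounded and adapted, and for some $b>p-1$,*
$$\theta(k):=\sup_{j\ge i\ge k}\big(\|E_0X_i\|_1+\|E_0(X_iX_j)-E(X_iX_j)\|_1\big)=O(k^{-b}).$$
*This covers bounded sequences with strong mixing coefficients $O(k^{-b})$.*
3. *$X_k=G((\varepsilon_{k+i})_{i\in\mathbb Z})$ with $(\varepsilon_i)$ i.i.d., and $\Theta_k:=\sum_{|i|\ge k}\|X_i-X_i'\|_p=O(k^{-b})$ for some $b>\frac12-\frac1p$. Here $X_i'$ is $X_i$ with $\varepsilon_0$ replaced by an independent copy.*

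For sequences as in case 2, [DMR] reaches $p\le4$ up to logarithms. The conclusion can fail when $b=p-1$ [DMR, Remark 3.1]. In case 3, [BLW, Corollary 2.1] needs a decay exponent that is at least $1$ and grows linearly in $p$.

Condition (3) requires a power saving. Theorem 3 therefore does not contain the borderline logarithmic cases of the abstract theorems in [DMP1, DMR]. No improvement is claimed for Hölder observables of hyperbolic automorphisms.

### Method

Suppose that two consecutive blocks are each coupled with a Gaussian walk. Concatenating the couplings adds their endpoint errors. Instead, we spread the first error over the second block as a drift.

By the Cameron–Martin formula and a dimension-free transport inequality, we can then restore an exact Gaussian bridge without moving the endpoint. The endpoint has an independent Gaussian component, so Lindeberg's method shows that it is nearly Gaussian. As a result, endpoint errors do not double when blocks are merged.

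Dyadic couplings go back to [KMT], and Chatterjee [Ch] uses an induction on bridges. Conditional quantile transforms are used as in [MR1]. Propositions 8 and 9 are modelled on Sakhanenko's inequalities for independent variables [Sa]. Other borrowed ideas are credited where they appear.

## 2. Conventions and quoted tools

For $x\in\mathbb R^N$, let $|x|$ be the Euclidean norm, and put
$$\Sigma(x)=\sum_ix_i,\qquad |x|_*=\max_k|x_1+\dots+x_k|\le\sqrt N\,|x|.$$
We write $\gamma_N$ for the standard Gaussian law and $W_Q$ for the Euclidean Wasserstein distance of order $Q$.

For $q\ge2$ put $\Phi_q(x)=\min(x^2,|x|^q)$. Then $\Phi_{q+1}\le\Phi_q$ and $\Phi_q(x+y)\le2^q(\Phi_q(x)+\Phi_q(y))$. Also $\Phi_q(x)\le|x|^p$ for $2\le p\le q$.

**Burkholder's inequality** [Bu, Theorem 21.1]. For martingale differences $d_k$, and for $\Phi=\Phi_q$ or $\Phi=|\cdot|^q$,
$$E\Phi\Big(\max_j\Big|\sum_{k\le j}d_k\Big|\Big)\le C_q\,E\Phi\Big(\Big(\sum_kE_{k-1}d_k^2\Big)^{1/2}\Big)+C_q\sum_kE\Phi(d_k).\tag{4}$$

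**Conditional coupling.** Let $V$ be a random vector, $\mathcal G$ a σ-field, $\nu$ a law, and $U$ a uniform variable independent of $\mathcal G\vee\sigma(V)$. There is a $\mathcal G\vee\sigma(V,U)$-measurable $V'$ of law $\nu$, independent of $\mathcal G$, such that
$$E|V-V'|^Q=E\,W_Q(\mathcal L(V\mid\mathcal G),\nu)^Q.\tag{5}$$
This follows from measurable selection of optimal plans [Vi, Corollary 5.22] and disintegration. If $V$ is real and its conditional law is continuous, the conditional quantile transform achieves (5) without $U$.

**Auxiliary randomness.** We attach to each time an infinite reserve of independent uniform variables, and we enlarge the filtration by the reserves attached to present and past times. Conditional expectations of the original variables are unchanged. Each construction on a block uses a fresh uniform variable attached to the last time of that block.

## 3. Three Gaussian lemmas

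Fix $Q>2$. Constants in this section depend only on $Q$. In particular they do not depend on the dimension. Put
$$\psi(t)=(t\tanh(t/2))^{Q/2},\qquad F(u)=(1+u)\,\psi(\log u)\quad(u>0).$$
The function $\psi$ increases with $|t|$ and is comparable to $\min(|t|^Q,|t|^{Q/2})$. Hence $\psi(t+t')\le C(\psi(t)+\psi(t'))$.

The function $F$ is convex. Indeed, $F(u)=(u+1)\chi\big(\frac{u-1}{u+1}\big)$, where $\chi(z)=(2z\operatorname{artanh}z)^{Q/2}$ is convex on $(-1,1)$.

The first lemma is an $L^Q$ variant of Talagrand's inequality [Ta]. The proof uses the flow argument of Otto and Villani [OV]; see also [LNP].

**Lemma 5.** *For every probability density $h$ with respect to $\gamma=\gamma_N$,*
$$W_Q(h\gamma,\gamma)^Q\le C\int F\Big(\frac{1+h}2\Big)d\gamma\le C'\int|h-1|^Q\,d\gamma .$$

*Proof.* First let $h$ be bounded, with $h\ge1/2$. Let $P_th(x)=\int h(e^{-t}x+\sqrt{1-e^{-2t}}\,y)\,d\gamma(y)$. Then
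$$\nabla P_th(x)=(e^{2t}-1)^{-1/2}\int y\,h(e^{-t}x+\sqrt{1-e^{-2t}}\,y)\,d\gamma(y).$$
Every probability density $g$ satisfies $|\int yg\,d\gamma|^2\le2\int g\log g\,d\gamma$, by the entropy inequality applied to linear functions. Put $\phi(u)=\log u-1+1/u\ge0$. Since $u\log u\ge u-1$,
$$|\nabla\log P_th|^2\le\frac2{e^{2t}-1}\cdot\frac{P_t(h\log h)-P_th\log P_th}{P_th}\le\frac2{e^{2t}-1}\cdot\frac{P_t(h\phi(h))}{P_th}.$$
Jensen's inequality now gives
$$\int|\nabla\log P_th|^Q\,P_th\,d\gamma\le\Big(\frac2{e^{2t}-1}\Big)^{Q/2}\int h\,\phi(h)^{Q/2}d\gamma .$$

The measures $(P_th)\gamma$ are transported by the flow of $-\nabla\log P_th$. This field is bounded and Lipschitz for $t$ away from $0$. Moreover, $(e^{2t}-1)^{-1/2}$ is integrable on $(0,\infty)$, and $u\phi(u)^{Q/2}\le CF(u)$ for $u\ge1/2$. Minkowski's inequality along the flow and weak lower semicontinuity of $W_Q$ give
$$W_Q(h\gamma,\gamma)^Q\le C\int F(h)\,d\gamma.\tag{6}$$
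Applying (6) to $(h\wedge n)/\int(h\wedge n)\,d\gamma$ and letting $n\to\infty$ extends it to all densities $h\ge1/2$.

For general $h$, put $\nu=h\gamma$ and $\bar\nu=(\nu+\gamma)/2$. We may assume that $\int F(\frac{1+h}2)d\gamma<\infty$. By (6), $\bar\nu$ has a finite $Q$-th moment, hence so does $\nu$. By convexity of $W_Q^Q$,
$$W_Q(\nu,\gamma)\le W_Q(\nu,\bar\nu)+W_Q(\bar\nu,\gamma)\le2^{-1/Q}W_Q(\nu,\gamma)+W_Q(\bar\nu,\gamma).$$
Together with (6) for $\bar\nu$, this proves the first inequality. The second holds because $F(u)\le C|u-1|^Q$ for $u\ge1/2$. ∎

**Lemma 6 (restoring the bridge).** *Let $g\sim\gamma_N$, and let $u,w$ be unit vectors. Let $R$ be a real random variable such that $Z=\langle g,u\rangle$ is independent of $(g-Zu,R)$. Write $g+Ru=b+\xi w$ with $b\perp w$, and let $\gamma'$ be the standard Gaussian law on $w^\perp$. Then*
$$E\,W_Q(\mathcal L(b\mid\xi),\gamma')^Q\le C\,E|R|^Q.$$

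*Proof.* Put $V=\exp(RZ-R^2/2)$. Conditioning on $(g-Zu,R)$ shows that $E\varphi(g+Ru)=E[V\varphi(g)]$ for bounded $\varphi$. So $g+Ru$ has density $H>0$ with respect to $\gamma_N$, where $H(g)=E(V\mid g)$. By convexity of $F$,
$$\int F(H)\,d\gamma_N\le EF(V)=E\psi(RZ-R^2/2)+E\psi(RZ+R^2/2)\le C\,E|R|^Q.$$

Use coordinates $(b,\xi)$, and put $\bar H(\xi)=\int H(b,\xi)\,d\gamma'(b)$. The conditional density of $b$ given $\xi$ is $H/\bar H$. Also $\int F(\bar H)\,d\gamma_1\le\int F(H)\,d\gamma_N$.

We claim that, for $y,z>0$,
$$zF\Big(\frac{1+y/z}2\Big)\le C\big(F(y)+F(z)+y\,\psi(\log z)\big).\tag{7}$$
If $y\ge z/2$, the left side is at most $4y\,\psi(\log y-\log z)$, and (7) follows. If $y<z/2$, the left side is at most $Cz$. In that case either $z\ge3/2$ and $z\le CF(z)$, or $z<3/2$, so that $y<3/4$ and $z\le CF(y)$. This proves (7).

By Lemma 5 and (7), the quantity to be estimated is at most
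$$C\int\bar H\,F\Big(\frac{1+H/\bar H}2\Big)d\gamma_N\le C\int\big(F(H)+F(\bar H)+H\psi(\log\bar H)\big)\,d\gamma_N .$$
The last term integrates to $\int\bar H\psi(\log\bar H)\,d\gamma_1\le\int F(\bar H)\,d\gamma_1$. ∎

**Lemma 7 (one Lindeberg step).** *There is $s_0=s_0(Q)\ge1$ with the following property. Let $s\ge s_0$, let $G,Z$ be standard normal, let $|R|\le s$, and let $Z$ be independent of $(G,R)$. Then*
$$W_Q\big(\mathcal L(G+R+sZ),\mathcal L(G+sZ)\big)\le C\Big(|ER|+\frac{|E(G+R)^2-1|}s+\frac{E|R|^3+\|R\|_2}{s^2}\Big).$$

*Proof.* Let $\mu=N(0,1+s^2)$, and write $\|\cdot\|$ for the norm of $L^Q(\mu)$. Let $k_y$ be the density of $N(y,s^2)$ with respect to $\mu$. We have $k_y(x)\le\sqrt2\,e^{xy/s^2}$. The derivative $\partial_y^ik_y(x)$ equals $s^{-i}k_y(x)$ times a Hermite polynomial in $(x-y)/s$. Under $\mu$, the variable $x/s$ is centered Gaussian with variance at most $2$. Hence
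$$\|\partial_y^ik_y\|\le Cs^{-i}e^{C_1y^2/s^2}\qquad(i=1,2,3).$$

Let $r_y$ be the remainder in the second-order Taylor expansion of $y\mapsto k_y$ at $0$. Then $\|\partial_yr_y\|\le Cs^{-3}y^2e^{C_1y^2/s^2}$. Since $|R|\le s$,
$$\|r_{G+R}-r_G\|\le Cs^{-3}|R|(G^2+R^2)e^{2C_1G^2/s^2}\le Cs^{-3}\big(|R|^3+|R|G^2e^{2C_1G^2/s^2}\big).$$
For the last step, distinguish $|G|\le s$ from $|G|>s$. If $s^2\ge16C_1$, Cauchy–Schwarz bounds the expectation by $Cs^{-3}(E|R|^3+\|R\|_2)$.

The density $h$ of $G+R+sZ$ with respect to $\mu$ satisfies $h-1=E(k_{G+R}-k_G)$. Therefore
$$\|h-1\|\le C\big(s^{-1}|ER|+s^{-2}|E(G+R)^2-1|+s^{-3}(E|R|^3+\|R\|_2)\big).$$
After rescaling, Lemma 5 gives $W_Q(h\mu,\mu)\le Cs\|h-1\|$. ∎

## 4. Merging blocks

In this section $K=2^J$ and $m\ge1$ are integers, $(\mathcal G_k)_{0\le k\le K}$ is a filtration, and $E_k=E(\cdot\mid\mathcal G_k)$.

For $1\le k\le K$ we are given $\mathcal G_k$-measurable variables $g_k\in\mathbb R^m$ and $R_k\in\mathbb R$. The vector $g_k$ has law $N(0,I_m/m)$ and is independent of $\mathcal G_{k-1}$. Thus $G_k=\Sigma(g_k)$ is standard normal. The variable $R_k$ may depend on $g_k$.

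Let $y(R)\in\mathbb R^{Km}$ be obtained by adding $R_k$ to the last coordinate of $g_k$ and concatenating. Call $g'$ *admissible* if it has law $N(0,I_{Km}/m)$, is $\mathcal G_K$-measurable, and is independent of $\mathcal G_0$.

**Proposition 8.** *Let $Q>2$ and $M>0$. Suppose that, for all $k$,*
$$E_{k-1}R_k=0,\qquad E_{k-1}(G_k+R_k)^2=1,\qquad E|R_k/M|^{Q-1}\le\epsilon,\qquad E|R_k/M|^{Q+1}\le\epsilon.$$
*Then some admissible $g'$ satisfies $E|y(R)-g'|_*^Q\le C_Q\,K\epsilon M^Q$.*

*Proof.* **Step 1: layers.** Put
$$R_k^i=R_k1_{\{|R_k|\le2^{i/2}\}},\qquad L_k^0=R_k^0,\qquad L_k^l=R_k^l-R_k^{l-1}\quad(l\ge1).$$
Let $\lambda_l=\max_k\|L_k^l\|_Q$. Then $\lambda_0^Q\le\epsilon M^Q$, and for $l\ge1$,
$$\lambda_l^Q\le\epsilon M^Q\min\big(2^{l/2}/M,\;M2^{-(l-1)/2}\big).$$
Hence $\Lambda:=\sum_l\lambda_l\le C\epsilon^{1/Q}M$. It suffices to construct an admissible $g'$ with $\||y(R)-g'|_*\|_Q\le CK^{1/Q}\Lambda$.

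Since $E_{k-1}R_k^2\le4$, we have $\mathbb P(L_k^l\ne0\mid\mathcal G_{k-1})\le8\cdot2^{-l}$. The conditional Hölder inequality gives
$$\big\|(E_{k-1}|L_k^l|^r)^{1/r}\big\|_Q\le C2^{-l/r}2^{l/Q}\lambda_l\qquad(r=1,2).\tag{8}$$
Apply (4) to $|L_k^l|-E_{k-1}|L_k^l|$ and use (8). For every interval $I$ with $|I|\le2^l$, this gives
$$\Big\|\sum_{k\in I}|L_k^l|\Big\|_Q\le C|I|^{1/Q}\lambda_l.\tag{9}$$

For a dyadic interval $I\subset(0,K]$ of length $2^i$, let $y_I$ be the restriction of $y(R^i)$ to the blocks indexed by $I$. Put
$$Y_I=\Sigma(y_I)=\sum_{k\in I}(G_k+R_k^i).$$

**Step 2: smoothed sums.** Let $Z$ be an independent standard normal variable. Define
$$\rho_i=\max_{I=(t,t+2^i]}\Big\|W_Q\big(\mathcal L(Y_I+2^{i/2}Z\mid\mathcal G_t),\,N(0,2^{i+1})\big)\Big\|_Q,$$
where the maximum is over dyadic intervals. We claim that
$$\sum_i2^{-i/Q}\rho_i\le C\Lambda.\tag{10}$$

For the finitely many $i$ with $2^{i/2}<s_0$, use the trivial bound $\rho_i\le2^i\Lambda$. For the other $i$, interpolate through
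$$\Xi_k=\sum_{t<j\le k}(G_j+R_j^i)+\sqrt{2^{i+1}-(k-t)}\;Z,\qquad t\le k\le t+2^i.$$
By convexity of $W_Q^Q$, the $L^Q$ norm of the distance between the conditional laws of $\Xi_k$ and $\Xi_{k-1}$ can only increase when $\mathcal G_t$ is replaced by $\mathcal G_{k-1}$.

Given $\mathcal G_{k-1}$, these two laws are a common translate of the laws of $G_k+R_k^i+sZ$ and $G_k+sZ$, where $s^2=2^{i+1}-(k-t)\ge2^i$. So Lemma 7 applies conditionally. By the two moment identities in the hypothesis,
$$|E_{k-1}R_k^i|\le\sum_{l>i}E_{k-1}|L_k^l|,\qquad |E_{k-1}(G_k+R_k^i)^2-1|\le4\sum_{l>i}(E_{k-1}|L_k^l|^2)^{1/2}.$$
Moreover,
$$E_{k-1}|R_k^i|^3+(E_{k-1}|R_k^i|^2)^{1/2}\le\sum_{l\le i}\Big(2^lE_{k-1}|L_k^l|+(E_{k-1}|L_k^l|^2)^{1/2}\Big).$$
Using (8) and adding the $2^i$ steps, we obtain
$$\rho_i\le C\sum_l2^{l/Q}\lambda_l\min(1,2^{(i-l)/2}).$$
Since $0<1/Q<1/2$, this proves (10).

**Step 3: the construction.** For each dyadic $I=(t,t+2^i]$ we construct a vector $g_I$ of $m2^i$ i.i.d. $N(0,1/m)$ variables. It will be $\mathcal G_{t+2^i}$-measurable and independent of $\mathcal G_t$. Put
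$$e_I=Y_I-\Sigma(g_I),\qquad\alpha_i=\max_{|I|=2^i}\|e_I\|_Q,\qquad\beta_i=\max_{|I|=2^i}\big\||y_I-g_I|_*\big\|_Q.$$
Start with $g_{\{k\}}=g_k$, so that $\alpha_0=\beta_0=\lambda_0$.

Let $I=(t,t+2^{i+1}]$ have left half $I'$ and right half $I''$. Put $N=m2^i$, and let $\mathbf 1$ denote a vector of ones. Define
$$x=\big(g_{I'},\;g_{I''}+e_{I'}\mathbf 1/N\big),\qquad \xi=\Sigma(x)=Y_{I'}+\Sigma(g_{I''}),\qquad b=x-\frac{\xi}{2N}\mathbf 1.$$

The vector $g_{I''}$ is independent of $\mathcal G_{t+2^i}$. So the law of $\xi$ given $\mathcal G_t$ is the continuous law considered in Step 2. Let $\Gamma\sim N(0,2^{i+1})$ be the conditional quantile transform of $\xi$. It is independent of $\mathcal G_t$ and is $\mathcal G_t\vee\sigma(\xi)$-measurable. It satisfies $\|\xi-\Gamma\|_Q\le\rho_i$.

Conditionally on $\mathcal G_t$, apply Lemma 6 with
$$g=\sqrt m\,(g_{I'},g_{I''}),\qquad u=\frac{(0,\mathbf 1)}{\sqrt N},\qquad w=\frac{\mathbf 1}{\sqrt{2N}},\qquad R=2^{-i/2}e_{I'}.$$
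Then $g+Ru=\sqrt m\,x$. The independence hypothesis holds because $g_{I''}$ is independent of $\mathcal G_{t+2^i}$, and the sum of $g_{I''}$ is independent of its projection onto $\mathbf 1^\perp$.

By (5), there is a vector $b'$, independent of $\mathcal G_t\vee\sigma(\xi)$, such that $\sqrt m\,b'$ is standard Gaussian on $w^\perp$ and
$$\big\||b-b'|\big\|_Q\le Cm^{-1/2}2^{-i/2}\alpha_i=CN^{-1/2}\alpha_i .$$
Set $g_I=b'+\Gamma\mathbf 1/(2N)$. Since $b'$, $\Gamma$ and $\mathcal G_t$ are mutually independent, $g_I$ has the required properties. Using $|\cdot|_*\le\sqrt{2N}\,|\cdot|$, we get
$$\big\||x-g_I|_*\big\|_Q\le\rho_i+C\alpha_i.\tag{11}$$

**Step 4: the errors.** Since $\Sigma(g_I)=\Gamma$,
$$e_I=e_{I''}+(\xi-\Gamma)+\sum_{k\in I}L_k^{i+1}.$$
The error $e_{I'}$ does not appear here. By (9),
$$\alpha_{i+1}\le\alpha_i+\rho_i+C2^{i/Q}\lambda_{i+1}.$$
Together with (10), this gives $\sum_i2^{-i/Q}\alpha_i\le C\Lambda$.

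Next,
$$|y_I-g_I|_*\le\max\big(|y_{I'}-g_{I'}|_*,\,|y_{I''}-g_{I''}|_*\big)+2|e_{I'}|+|x-g_I|_*+\sum_{k\in I}|L_k^{i+1}|.$$
By (9) and (11),
$$\beta_{i+1}\le2^{1/Q}\beta_i+C\big(\alpha_i+\rho_i+2^{i/Q}\lambda_{i+1}\big).$$
Dividing by $2^{(i+1)/Q}$ and summing gives $\beta_J\le CK^{1/Q}\Lambda$.

Finally, $|y(R)-y_{(0,K]}|_*\le\sum_{l>J}\sum_k|L_k^l|$. By (9), this has $L^Q$ norm at most $CK^{1/Q}\Lambda$. Take $g'=g_{(0,K]}$. ∎

We now remove the exact moment conditions. Write $\operatorname{sd}_{k-1}$ for the conditional standard deviation given $\mathcal G_{k-1}$.

**Proposition 9.** *Let $q\ge2$, $M>0$ and $R_k\in L^2$. Put*
$$v_k=|E_{k-1}R_k|+|\operatorname{sd}_{k-1}(G_k+R_k)-1|.$$
*Then some admissible $g'$ satisfies*
$$E\Phi_{q+1}\Big(\frac{|y(R)-g'|_*}M\Big)\le C_qK\max_kE\Phi_q\Big(\frac{R_k}M\Big)+C_qE\Phi_q\Big(\frac1M\sum_kv_k\Big).$$
*By scaling, the same holds when all Gaussian coordinates have variance $1$, with $\sqrt m$ in place of $1$ in the definition of $v_k$.*

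*Proof.* Let $\epsilon=\max_kE\Phi_q(R_k/M)$. Let $R_k'$ and $H_k$ be the conditionally centered versions of $R_k1_{\{|R_k|\le M\}}$ and $R_k1_{\{|R_k|>M\}}$. Then
$$R_k=E_{k-1}R_k+R_k'+H_k,\qquad EH_k^2\le\epsilon M^2,\qquad E|R_k'|^r\le2^r\epsilon M^r\quad(r\ge q).$$
Put $s_k=\operatorname{sd}_{k-1}(G_k+R_k')$. The conditional triangle inequality gives
$$|s_k-1|\le(E_{k-1}R_k'^2)^{1/2},\qquad|s_k-1|\le v_k+(E_{k-1}H_k^2)^{1/2}.\tag{12}$$

Define $\hat R_k=(G_k+R_k')/s_k-G_k$ if $s_k\ge1/2$, and $\hat R_k=0$ otherwise. Then $E_{k-1}\hat R_k=0$ and $E_{k-1}(G_k+\hat R_k)^2=1$. Also
$$|\hat R_k|\le2|R_k'|+2|s_k-1||G_k|.$$
Since $G_k$ is independent of $s_k$, (12) gives $E|\hat R_k/M|^r\le C\epsilon$ for $q\le r\le q+2$. Proposition 8 with $Q=q+1$ provides an admissible $g'$ with
$$E\big(|y(\hat R)-g'|_*/M\big)^{q+1}\le CK\epsilon .$$

The variables $d_k=R_k'-\hat R_k+H_k$ are martingale differences, and $E\Phi_q(d_k/M)\le C\epsilon$. If $s_k\ge1/2$, the conditional standard deviation of $R_k'-\hat R_k$ equals $|s_k-1|$. Otherwise it is at most $1+s_k\le3|s_k-1|$. By (12),
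$$\Big(\sum_kE_{k-1}d_k^2\Big)^{1/2}\le3\sum_kv_k+4\Big(\sum_kE_{k-1}H_k^2\Big)^{1/2}.$$
Finally,
$$|y(R)-y(\hat R)|_*\le\sum_kv_k+\max_j\Big|\sum_{k\le j}d_k\Big|.$$
Applying (4) to $d_k/M$ with $\Phi=\Phi_q$ completes the proof. ∎

## 5. Proofs of Theorem 3 and Corollary 4

We return to the setting of Theorem 3. Put $\delta=1/p-\tau>0$ and $q=4p$.

### 5.1 The variance

Let $U_m=E_mS_m-E_0S_m$. By (3), $\|S_m-U_m\|_p\le Cm^\tau$. The variables $U_m$ and $U_m\circ\vartheta^m$ are orthogonal, so
$$\big|\|S_{2m}\|_2-\sqrt2\,\|S_m\|_2\big|\le Cm^\tau .$$
Since $\tau<1/2$, the limit $\sigma$ exists, and $|\|S_m\|_2-\sigma\sqrt m|\le Cm^\tau$ whenever $m$ is a power of two.

For such $m$, put $V_m=|(E_0S_m^2)^{1/2}-\sigma\sqrt m|$. By (3) and the conditional triangle inequality,
$$\|V_m\|_p+\big\|(E_0U_m^2)^{1/2}-\sigma\sqrt m\big\|_p\le Cm^\tau.\tag{13}$$

### 5.2 Short blocks

Write $S_m^*=\max_{k\le m}|S_k|$.

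**Lemma 10.** *Let $\ell_N\le2^N$ be powers of two. Suppose that either $\sigma=0$, or $\ell_N\le2^{N/(4p)}$ for all $N$. Then*
$$\sum_N\frac{2^N}{\ell_N}\,E\Phi_q\big(2^{-N/p}S_{\ell_N}^*\big)<\infty.$$

*Proof.* We use chaining with minima of adjacent increments, as in [Bi, §10]. Put
$$\mu_0=|X_1|,\qquad\mu_{l+1}=\min\big(|S_{2^l}|,\,|S_{2^{l+1}}-S_{2^l}|\big).$$
For a random variable $U$ and $l\le j$, write $[U]_{l,j}=\max_{0\le i<2^{j-l}}U\circ\vartheta^{i2^l}$. Then
$$|S_{2^j}|\le\sum_{l\le j}[\mu_l]_{l,j},\qquad S_{2^j}^*\le2\sum_{l\le j}[\mu_l]_{l,j}.$$

The first inequality follows by induction from $|x+y|\le\max(|x|,|y|)+\min(|x|,|y|)$. For the second, note that each $0<k<2^j$ is the midpoint of a dyadic interval of some length $2^l$. At one endpoint $k'$ of that interval, $|S_k-S_{k'}|\le[\mu_l]_{l,j}$. Repeating this with strictly increasing $l$ leads to $0$ or $2^j$.

Define
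$$\zeta_l=(\mu_l-\sigma4^l)_+,\qquad h_j=\sum_{l\le j}[\zeta_l]_{l,j},\qquad b_j=1+\sum_{l\le j}2^{-l/p}\|\zeta_l\|_p.$$
For $m=2^j$ we have
$$|S_m|\le2\sigma m^2+h_j,\qquad S_m^*\le4\sigma m^2+2h_j,\qquad\|h_j\|_p\le m^{1/p}b_j.\tag{14}$$

Let $Y=E_mS_m$ and $S'=S_{2m}-S_m$. Put $h=(|Y|-2\sigma m^2)_+$ and $u=(|Y|-4\sigma m^2)_+$. By (3) and (14), $\|h\|_p\le Cm^{1/p}b_j$. Also $u\le h$ and $4\sigma^2m^4u^{p-2}\le h^p$. Since $u$ is $\mathcal F_m$-measurable,
$$\begin{aligned}E\min(u,|S'|)^p&\le E\big(u^{p-2}E_mS'^2\big)\le2\sigma^2m\,Eu^{p-2}+2\|u\|_p^{p-2}\|V_m\|_p^2\\&\le m^{-3}\|h\|_p^p+Cm^{2\tau}\|h\|_p^{p-2}\le Cb_j^p\,m^{1-2\delta}.\end{aligned}$$
Now $\zeta_{j+1}\le|S_m-Y|+\min(u,|S'|)$, so
$$b_{j+1}-b_j=2^{-(j+1)/p}\|\zeta_{j+1}\|_p\le Cb_j2^{-2\delta j/p}.$$
Thus $(b_j)$ is bounded, and $E\zeta_l^p\le C2^{l(1-2\delta)}$.

We have $h_j\le C\max_{l\le j}2^{\delta l/p}[\zeta_l]_{l,j}$. Since $2<p<q$, we also have $\sum_N2^N\Phi_q(2^{-N/p}x)\le C|x|^p$ for all $x$. So the term $h_j$ in (14) contributes to the series at most
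$$C\sum_l2^{-l}\sum_N2^NE\Phi_q\big(2^{-N/p}2^{\delta l/p}\zeta_l\big)\le C\sum_l2^{-l+\delta l}E\zeta_l^p<\infty.$$
The deterministic term contributes at most $C\sum_N2^N(\sigma\ell_N^22^{-N/p})^{4p}\le C\sum_N2^{-N}$. ∎

If $\sigma=0$, take $\ell_N=2^N$. Lemma 10 gives $S_{2^N}^*=o(2^{N/p})$ almost surely, which proves Theorem 3 in this case. From now on we normalize $\sigma=1$.

### 5.3 A bounded number of merging steps

Fix $n=2^N$. Put $M=n^{1/p}$, $\eta=\delta/(4p)$ and $r=\lceil1/\eta\rceil$. Let $m_0$ be the largest power of two not exceeding $n^{1/(4p)}$, and set
$$m_{j+1}=\min\big(n,\,2^{\lceil\eta N\rceil}m_j\big).$$
Then $m_r=n$, and $r$ does not depend on $N$.

Partition $(n,2n]$ into blocks $I=(t,t+m_j]$, and write $X_I=(X_i)_{i\in I}$. By induction on $j\le r$, we construct standard Gaussian vectors $Z_I$ that are $\mathcal F_{t+m_j}$-measurable, independent of $\mathcal F_t$, and satisfy
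$$\frac n{m_j}\,E\Phi_{q+j}\big(|X_I-Z_I|_*/M\big)\le\epsilon_{N,j},\qquad\text{where }\sum_N\epsilon_{N,j}<\infty.\tag{15}$$

For $j=0$, take $Z_I$ independent of the process. Then (15) follows from Lemma 10 and the bound
$$nE(|Z_I|_*/M)^q\le Cn(m_0/M)^q\le Cn^{-2}.$$

For the inductive step, put $m=m_j$ and $K=m_{j+1}/m\le2n^\eta$. Split $I=(t,t+Km]$ into consecutive blocks $I_1,\dots,I_K$ of length $m$. Apply the rescaled Proposition 9, with exponent $q+j$, to
$$\mathcal G_k=\mathcal F_{t+km},\qquad g_k=Z_{I_k},\qquad Y_k=E(\Sigma(X_{I_k})\mid\mathcal G_k),\qquad R_k=Y_k-\Sigma(g_k).$$
Let $Z_I$ be the resulting Gaussian vector.

Put $D_k=|X_{I_k}-Z_{I_k}|_*$ and $w_k=|\Sigma(X_{I_k})-Y_k|$. By (3) and (13), $\|v_k\|_p+\|w_k\|_p\le Cm^\tau$. Moreover,
$$|R_k|\le D_k+w_k,\qquad|X_I-y(R)|_*\le\max_kD_k+\sum_kw_k.$$
Using $\Phi_{q+j}(x)\le|x|^p$ for the terms involving $v_k$ and $w_k$, we get
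$$E\Phi_{q+j+1}\big(|X_I-Z_I|_*/M\big)\le CK\max_kE\Phi_{q+j}(D_k/M)+C(Km^\tau)^p/n.$$
Multiply by $n/(Km)$. Since $m\ge\frac12n^{1/(4p)}$,
$$K^{p-1}m^{\tau p-1}=K^{p-1}m^{-p\delta}\le Cn^{\eta(p-1)-\eta p}=Cn^{-\eta}.$$
So (15) holds at level $j+1$, with $\epsilon_{N,j+1}=C(\epsilon_{N,j}+n^{-\eta})$.

At level $r$ we have, for each $N\ge0$, a standard Gaussian vector on $I^{(N)}=(2^N,2^{N+1}]$. It is $\mathcal F_{2^{N+1}}$-measurable and independent of $\mathcal F_{2^N}$. Take $Z_1$ from the reserve at time $1$. Together these vectors form an i.i.d. sequence independent of $\mathcal F_0$. By (15),
$$\sum_N\Phi_{q+r}\big(2^{-N/p}|X_{I^{(N)}}-Z_{I^{(N)}}|_*\big)<\infty\quad\text{almost surely.}$$
Hence the error on $I^{(N)}$ is $o(2^{N/p})$. Summing over the blocks gives $\Delta_n=o(n^{1/p})$. This proves Theorem 3. ∎

### 5.4 Proof of Corollary 4

We use two observations.

**(a)** Since $|\sqrt x-\sqrt y|\le\sqrt{|x-y|}$, the third term of (3) is at most $\|E_0S_n^2-ES_n^2\|_{p/2}^{1/2}$.

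**(b)** Replacing $S_n$ by another variable $\tilde S_n$ changes each term of (3) by at most $2\|S_n-\tilde S_n\|_p$.

*Case 1* follows at once from (a).

*Case 2.* We may assume $b<p$. For $1\le i\le j$,
$$\|E_0(X_iX_j)-E(X_iX_j)\|_1\le C\min(\theta(i),\theta(j-i))\le Cj^{-b}.$$
By boundedness, the corresponding $L^{p/2}$ norm is $O(j^{-2b/p})$, and $\|E_0X_j\|_p=O(j^{-b/p})$. Summing and using (a) gives (3) with $\tau=1-b/p<1/p$.

*Case 3.* We may assume $b<1/2$. Let $\mathcal F_k=\sigma(\varepsilon_i:i\le k)$ and $\tilde S_n=E(S_n\mid\varepsilon_1,\dots,\varepsilon_n)$. All three terms of (3) vanish for $\tilde S_n$. Reveal the remaining $\varepsilon_j$ one at a time. Burkholder's square function inequality gives
$$\|S_n-\tilde S_n\|_p^2\le C\sum_{j\notin[1,n]}\Big(\sum_{k=1}^n\|X_{k-j}-X'_{k-j}\|_p\Big)^2\le C\Big(\sum_{i=1}^n\Theta_i^2+n\Theta_n^2\Big)\le Cn^{1-2b}.$$
By (b), condition (3) holds with $\tau=1/2-b<1/p$. ∎

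## 6. Proof of Theorem 1

First suppose that (1) holds with $\theta>1$. Let $f_{<b}$ be the Fourier sum over $|w|<b$. By Hausdorff–Young, $\|f-f_{<b}\|_p\le C(\log b)^{-\theta(1-1/p)}$. The Lipschitz constant of $f_{<b}$ is $O(b^{d+1})$. Taking $b\asymp t^{-1/(2d+2)}$ gives (2) with $a=\theta(1-1/p)$.

Now assume (2). Without loss of generality, $1-1/p<a<1$. We verify (3) with $\tau=1-a$.

### 6.1 The unstable space

Let $E^u\subset\mathbb R^d$ be the spectral subspace of $A$ for the eigenvalues of modulus greater than one. Let $B=A^{\mathsf T}$, and let $|w|_u$ be the length of the orthogonal projection of $w$ onto $E^u$. Choose $\kappa>0$ such that $|A^{-k}v|\le Ce^{-\kappa k}|v|$ for $v\in E^u$ and $k\ge0$. Then
$$|B^kw|_u\ge ce^{\kappa k}|w|_u\quad(k\ge0),\qquad\quad|w|_u\ge c|w|^{-d}\quad(w\in\mathbb Z^d\setminus\{0\}).\tag{16}$$
The first bound follows from $\langle w,v\rangle=\langle B^kw,A^{-k}v\rangle$.

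The second bound is Katznelson's lemma [Ka]; we include a proof. Write $w=w_u+w_{cs}$ according to the eigenvalues of $B$ of modulus $>1$ and $\le1$. The second spectral subspace is $(E^u)^\perp$, so $|w_u|\le C|w|_u$.

The minimal polynomial $P$ of $w$ under $B$ is a monic integer divisor of the characteristic polynomial. By Kronecker's theorem and ergodicity, it has a root of modulus $>1$. Let $P_{cs}$ be the monic factor of $P$ containing the roots of modulus $\le1$, and let $s=\deg P_{cs}<\deg P$. Then $P_{cs}(B)w_{cs}=0$, and so
$$w\wedge Bw\wedge\dots\wedge B^sw=w\wedge\dots\wedge B^{s-1}w\wedge P_{cs}(B)w_u.$$
The left side is a nonzero integer multivector. Hence $1\le C|w|^s|w|_u$, which proves (16).

### 6.2 A filtration

We use a Gaussian-smoothed substitute for Le Borgne's filtration by pieces of unstable leaves [LB].

Let $x$ be uniform on $\mathbb T^d$. Let $(\xi_j)_{j\in\mathbb Z}$ be i.i.d. standard Gaussian vectors in $E^u$, independent of $x$. Put $\vartheta(x,(\xi_j))=(Tx,(\xi_{j+1}))$, and define
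$$\eta_k=\sum_{j>k}A^{k-j}\xi_j,\qquad Y_k=T^kx-\eta_k\in\mathbb T^d,\qquad\mathcal F_k=\sigma(Y_k,\ \xi_j:j\le k).$$
Since $Y_{k+1}=TY_k+\xi_{k+1}$ and $T$ is invertible, the filtration is increasing. Also $\mathcal F_k=\vartheta^{-k}\mathcal F_0$.

Each $Y_k$ is uniform and independent of $(\xi_j)$. Therefore $\eta_k$ is independent of $\mathcal F_k$. It is a nondegenerate Gaussian vector in $E^u$. As $x=Y_0+\eta_0$, every $w\in\mathbb Z^d\setminus\{0\}$ satisfies
$$\big|E_0e^{2\pi i\langle w,x\rangle}\big|\le e^{-c|w|_u^2}\le C/|w|_u.\tag{17}$$

For $k\ge1$ we have $x=T^{-k}Y_k+A^{-k}\eta_k$. The first summand is uniform, $\mathcal F_k$-measurable and independent of the second. The second has length at most $e^{-\kappa k/2}$ outside an event of exponentially small probability. By (2),
$$\|X_0-E_kX_0\|_p\le2\|f(x)-f(T^{-k}Y_k)\|_p\le Ck^{-a}.\tag{18}$$
Thus $\|S_n-E_nS_n\|_p\le Cn^{1-a}$.

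### 6.3 Conditional mean and variance

Choose $C_0>0$ with $\|A^{\pm1}\|\le e^{C_0}$. Choose $\epsilon\in(0,1/2)$ with $dC_0\epsilon\le\kappa/8$, and put $\beta=\kappa\epsilon/(8d)$.

Let $f_k$ be the convolution of $f$ with the product Fejér kernel of order $D=\lceil e^{\beta k}\rceil$. It is a centered trigonometric polynomial with frequencies $|w|\le Ce^{\beta k}$ and coefficients bounded by $\|f\|_1$. The kernel has mass $O(D^{-1/2})$ outside the ball of radius $D^{-1/2}$. So (2) gives $\|f-f_k\|_p\le Ck^{-a}$.

Put $\tilde X_k=f_k(T^kx)$ and $\tilde S_n=\sum_{k=1}^n\tilde X_k$. Then $\|S_n-\tilde S_n\|_p\le Cn^{1-a}$. By (16) and (17),
$$\|E_0\tilde X_k\|_\infty\le Ce^{(2d\beta-\kappa)k},\tag{19}$$
which is summable.

For $k\le l$, the product $\tilde X_k\tilde X_l$ is a sum of $O(e^{2d\beta l})$ characters with bounded coefficients. Their frequencies are
$$z=B^k(w+B^{l-k}w'),\qquad0<|w|,|w'|\le Ce^{\beta l}.$$
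Suppose that $z\ne0$ and that $l$ is large.

- If $l-k\le\epsilon l$, then $k\ge l/2$, and (16) gives
$$|z|_u\ge ce^{\kappa l/2-d(\beta+C_0\epsilon)l}\ge ce^{\kappa l/4}.$$
- If $l-k>\epsilon l$, then (16) gives
$$|w+B^{l-k}w'|_u\ge ce^{(\kappa\epsilon-d\beta)l}-Ce^{\beta l}\ge e^{\kappa\epsilon l/2}.$$

In both cases $|z|_u\ge ce^{\kappa\epsilon l/2}$. The terms with $z=0$ add up to $E(\tilde X_k\tilde X_l)$. So (17) gives
$$\|E_0(\tilde X_k\tilde X_l)-E(\tilde X_k\tilde X_l)\|_\infty\le Ce^{-\kappa\epsilon l/4}\qquad(1\le k\le l).$$

Hence $E_0\tilde S_n$ and $E_0\tilde S_n^2-E\tilde S_n^2$ are uniformly bounded. By observations (a) and (b) of §5.4, the first and third terms of (3) are $O(n^{1-a})$. Theorem 3 now gives ASIP($p$).

It remains to identify $\sigma^2$. Let $\pi_j=\|E_jX_0-E_{j-1}X_0\|_2$. By (19), $\|E_{-k}X_0\|_2\le Ck^{-a}$. With (18), this shows that $X_0=\sum_j(E_j-E_{j-1})X_0$ and that $\sum_{|j|>k}\pi_j^2\le Ck^{-2a}$.

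Since $a>1/2$, Cauchy–Schwarz on dyadic ranges gives $\sum_j\pi_j<\infty$. By orthogonality,
$$\sum_k|E(X_0X_k)|\le\Big(\sum_j\pi_j\Big)^2<\infty.$$
Therefore $ES_n^2/n$ converges to the sum of the covariance series. ∎

## 7. Proof of Theorem 2

Let $C_0$ be as in §6.3, and let $L$ range over the sufficiently large powers of two. Let $U_L\subset\mathbb T^d$ be the ball of radius $e^{-2C_0L}$ about $0$. Put $n_L=\lceil1/\mathbf m(U_L)\rceil$, so that $\log n_L\asymp L$.

**Choice of centers.** For $i\ne j$ the matrix $A^i-A^j$ is nonsingular, so it induces a measure-preserving endomorphism of $\mathbb T^d$. This has two consequences.

First, the set of $y$ such that $\operatorname{dist}(T^iy,T^jy)\le2e^{-C_0L}$ for some $0\le i<j<L$ has measure at most $CL^2e^{-dC_0L}\le1/4$. For every other $y$, the sets $T^i(y+U_L)$, $0\le i<L$, are disjoint.

Second, for $(x,y)$ uniform on $\mathbb T^{2d}$, the events $\{T^kx-y\in U_L\}$, $1\le k\le n_L$, are pairwise independent. The number of them that occur has mean $\nu\ge1$ and second moment at most $\nu+\nu^2$. By Cauchy–Schwarz, at least one occurs with probability at least $1/2$.

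We can therefore fix $y_L$ such that the sets $T^i(y_L+U_L)$, $0\le i<L$, are disjoint and the set
$$\mathcal E_L=\{x:\ T^kx\in y_L+U_L\text{ for some }1\le k\le n_L\}$$
has measure at least $1/4$.

**The observable.** Put
$$F_L=n_L^{1/p}L^{-a-1/p}\sum_{0\le i<L}1_{T^i(y_L+U_L)},\qquad F=\sum_LF_L,\qquad f=F-\int F\,d\mathbf m.$$
By disjointness, $\|F_L\|_p\le2L^{-a}$, so $f\in L^p$.

For $0\le i<L$ and $|h|\le t$,
$$\mathbf m\big(U_L\,\triangle\,(U_L+A^{-i}h)\big)\le C\,\mathbf m(U_L)\,e^{3C_0L}t.$$
Hence $\omega_p(F_L,t)\le CL(e^{3C_0L}t)^{1/p}$. Use this bound for $L\le|\log t|/(6C_0)$, and use $\omega_p(F_L,t)\le4L^{-a}$ for the remaining $L$. Summing gives (2).

**The lower bound.** If $x\in\mathcal E_L$, then for some $1\le k\le n_L$,
$$S_{k+L-1}-S_{k-1}\ge n_L^{1/p}L^{1-1/p-a}-L\int F\,d\mathbf m .$$
For any i.i.d. Gaussian sequence, $\max_{i\le2n_L}|Z_i|=O(\sqrt L)$ almost surely. The corresponding Gaussian increment is therefore $O(L^{3/2})$.

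So, almost surely, for all large $L$ with $x\in\mathcal E_L$,
$$\Delta_{2n_L}\ge\tfrac13\,n_L^{1/p}L^{1-1/p-a}.$$
By the reverse Fatou lemma, $\mathbf m(\limsup_L\mathcal E_L)\ge1/4$. Since $L\asymp\log n_L$, the theorem follows. ∎
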